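# Amenable subalgebras and $L^2$-rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a nonamenable II$_1$ factor with a Cartan subalgebra, or with any diffuse amenable regular subalgebra, is $L^2$-rigid. Nothing is assumed about approximation properties or about the domains of the derivations. A relative version gives a dichotomy for all nonamenable groups: either every free ergodic probability measure preserving action has a unique Cartan subalgebra, or the Bernoulli shift is $\mathcal U_{\rm fin}$-cocycle superrigid. The main tool is an inequality which controls an $L^2$-deformation on the unit ball of an amenable subalgebra by its behaviour along any one weakly null sequence of unitaries.

## 0. Introduction.

The free group factors do not have property Gamma, they are prime [Ge], and they have no Cartan subalgebra [V]. Peterson [Pe] found a cohomological explanation for the first two facts. A finite von Neumann algebra $N$ is *$L^2$-rigid* if, for every trace preserving inclusion $N\subset M$ and every densely defined real closable derivation $\delta$ from $M$ into $(L^2M\otimes L^2M)^{\oplus\infty}$, the semigroup $\phi_t=\exp(-t\delta^*\bar\delta)$ converges to the identity uniformly in $\|\cdot\|_2$ on $(N)_1$. He proved that a nonamenable II$_1$ factor is $L^2$-rigid if it is not prime or has property Gamma.

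Cartan subalgebras have been treated by this approach under additional hypotheses. Ozawa and Popa [OP1], [OP2], Dabrowski [Da], and Popa and Vaes [PV] use weak amenability, or the complete metric approximation property, to produce vectors which are almost invariant under the normalizer. Dabrowski and Ioana [DI] assume that the derivation is algebraic or has Lipschitz conjugate variables. It then dilates into a free product, where [I] applies. Free entropy methods [V], [H] require microstates. We will show that none of these hypotheses is needed.

**0.1. Theorem.** *Let $N$ be a finite von Neumann algebra with no amenable direct summand. If $N$ has a diffuse amenable regular von Neumann subalgebra, then $N$ is $L^2$-rigid. In particular, every nonamenable II$_1$ factor with a Cartan subalgebra is $L^2$-rigid.*

The proof allows an arbitrary coefficient algebra, and it applies to the Ornstein–Uhlenbeck derivation of a Bernoulli shift. This links uniqueness of Cartan subalgebras to cocycle superrigidity. An action is *$\mathcal U_{\rm fin}$-cocycle superrigid* if every cocycle with values in a closed subgroup of the unitary group of a separable II$_1$ factor is cohomologous to a homomorphism.

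**0.2. Theorem.** *Every countable nonamenable group $\Gamma$ has at least one of the following properties.*

1. *For every trace preserving action of $\Gamma$ on a finite von Neumann algebra $A$, every amenable regular subalgebra $Q\subset A\rtimes\Gamma$ satisfies $Q\prec A$. In particular, for every free ergodic probability measure preserving action, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy.*
2. *$L\Gamma$ is $L^2$-rigid, and the Bernoulli shift $\Gamma\curvearrowright[0,1]^\Gamma$ is $\mathcal U_{\rm fin}$-cocycle superrigid.*

Thus a single cocycle of the Bernoulli shift which does not untwist forces uniqueness of the Cartan subalgebra for all free ergodic actions. The closest earlier results concern weakly amenable groups, where a dichotomy of this type is obtained by combining the work of Boutonnet, Ioana and Peterson [BIP] on proper proximality with that of Ding [Di].

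Popa proved cocycle superrigidity for Bernoulli shifts of property (T) groups and of nonamenable products of infinite groups [P3], [P4]. Further classes were found by Peterson and Sinclair [PS], Tucker-Drob [TD] and Ding [Di]. Read in the other direction, Theorem 0.2 gives the following. It covers $\mathbb Z\wr\mathbb F_2$, the test case singled out in [PS].

**0.3. Corollary.** *Let $\Gamma$ be a countable nonamenable group. Its Bernoulli shift on $[0,1]^\Gamma$ is $\mathcal U_{\rm fin}$-cocycle superrigid if $\Gamma$ has an infinite amenable normal subgroup, or if $L\Gamma$ has a Cartan subalgebra, or if the crossed product of some free ergodic probability measure preserving action of $\Gamma$ has two Cartan subalgebras which are not unitarily conjugate.*

Peterson and Thom [PT] showed that a cocycle from an amenable group into its regular representation is either bounded or proper. Our main estimate gives a von Neumann algebra version of this statement.

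**0.4. Theorem.** *Let $\{\phi_t\}$ be the semigroup of a real closable derivation from $M$ into $(L^2M\otimes L^2M)^{\oplus\infty}$. Let $Q\subset M$ be amenable, and let $u_k\in\mathcal U(Q)$ converge weakly to $0$. Then for every $t>0$,*
$$\sup_{b\in(Q)_1}\|b-\phi_t(b)\|_2^2\le 12\,\liminf_k\|u_k-\phi_t(u_k)\|_2 .$$

In particular, an amenable subalgebra is $L^2$-rigid in $M$ as soon as one of its diffuse subalgebras is. Compare the study of maximal rigid subalgebras in [dSHHS].

We describe the method in the setting of Theorem 0.4. Since $Q$ is amenable, $q^{\rm op}\otimes x\mapsto\tau(q\phi_t(x))$ is a state on $Q^{\rm op}\otimes_{\min}M$. At $t=0$ it is singular with respect to $\tau\otimes\tau$. A derivation into the coarse bimodule behaves like the generator of a jump process with absolutely continuous jumps. One therefore expects that the state cannot move without acquiring a normal part. In Section 3 we prove this by differentiating Uhlmann's fidelity [U] along the semigroup.

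The normal part is canonical, so its square root is almost invariant under the normalizer of $Q$. This vector replaces the one which [OP1] and [PV] obtain from weak amenability. In Section 4 we apply to it the spectral gap argument of [OP1], [OP2], and then pass to the normalizer as in [Pe]. Section 5 contains the applications to groups, using the comultiplication as in [PV].

## 1. Preliminaries and notation.

All von Neumann algebras have separable predual. Finite ones carry a fixed normal faithful trace $\tau$. Inner products are linear in the first variable. We write $\bar q=(q^*)^{\rm op}$.

Let $\delta$ be a densely defined real closable derivation from a finite von Neumann algebra $M_0$ into a Hilbert bimodule $\mathcal K$. We denote its closure again by $\delta$, and use the following facts from [DL], [CiS]. The bounded elements in the domain of $\delta$ form a $*$-algebra on which $\delta$ is a derivation. This algebra is closed under smooth functional calculus of self-adjoint elements. With $\Delta=\delta^*\delta$, the maps $\phi_t=e^{-t\Delta}$ are unital, completely positive and trace preserving.

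Reality provides an antiunitary involution $\mathcal J$ of the bimodule generated by the range of $\delta$, with $\mathcal J(x\delta(y)z)=z^*\delta(y^*)x^*$. The bilinear form $(\xi,\eta)=\langle\xi,\mathcal J\eta\rangle$ is symmetric, and
$$(x\xi y,\eta)=(\xi,y\eta x),\qquad \tau(\Delta(x)y)=(\delta x,\delta y).$$

We keep the symbols $\delta,\phi_t$ for ${\rm id}\otimes\delta$ and ${\rm id}\otimes\phi_t$. For any finite von Neumann algebra $\mathcal C$, this gives a real closed derivation on $\mathcal C\bar\otimes M_0$ which vanishes on $\mathcal C$.

For a Hilbert space $\mathcal L$ and $\xi\in\mathcal L\otimes L^2M_0$, define $D_s\xi\in L^2([0,s];\mathcal L\otimes\mathcal K)$ by $(D_s\xi)(r)=\delta\phi_r(\xi)$. Then
$$2\|D_s\xi\|^2=\|\xi\|^2-\|\phi_s\xi\|^2\ge\|\xi-\phi_s\xi\|^2. \tag{1.1}$$
So $\phi_s\to{\rm id}$ uniformly on a bounded set if and only if $\|D_s\,\cdot\,\|\to0$ uniformly on it. We write $\phi(a)$ for the function $r\mapsto\phi_r(a)$, acting pointwise.

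Let $\mathcal H_t$ be the bimodule of $\phi_t$, with cyclic vector $\Omega_t$ satisfying $\langle x\Omega_ty,\Omega_t\rangle=\tau(\phi_t(x)y)$. Then $\|x\Omega_{2s}-\Omega_{2s}x\|=2\|D_sx\|$.

**1.1. Lemma.** *If $\mathcal G$ is a group of unitaries, then $\sup_{x\in(\mathcal G'')_1}\|D_sx\|\le2\sup_{u\in\mathcal G}\|D_su\|$.*

*Proof.* Let $c=\sup_{\mathcal G}\|D_su\|$. The vector of minimal norm in the closed convex hull of $\{u\Omega_{2s}u^*\}$ is $\mathcal G''$-central and lies within $2c$ of $\Omega_{2s}$. Hence $\|x\Omega_{2s}-\Omega_{2s}x\|\le4c$ for $x\in(\mathcal G'')_1$. $\square$

**1.2. Definition.** A von Neumann subalgebra $N_0\subset M_0$ is *transverse* if there is a set $\mathcal T\subset\mathcal K$ with dense linear span such that
$$\langle\phi_r(x)\zeta y,\zeta\rangle=\tau(x)\tau(y)=\langle y\zeta\phi_r(x),\zeta\rangle$$
for all $\zeta\in\mathcal T$, $x\in N_0$, $y\in M_0$ and $r\ge0$.

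*Example 1*: If $\mathcal K=(L^2M_0\otimes L^2M_0)^{\oplus\infty}$, then every subalgebra of $M_0$ is transverse. Take for $\mathcal T$ the vectors $v\otimes w$ in the various summands, with $v,w$ unitary.

*Example 2*: Let $\Gamma$ act by the shift $\alpha$ on $\mathbb R^\Gamma$ with the standard Gaussian product measure. This action is isomorphic to $\Gamma\curvearrowright[0,1]^\Gamma$. Let $P_0$ be a II$_1$ factor with the trivial action, and put
$$C=L^\infty(\mathbb R^\Gamma)\bar\otimes P_0,\qquad M_0=C\rtimes\Gamma,\qquad\mathcal K=L^2\langle M_0,e_C\rangle .$$
For bounded smooth cylinder functions $c$ with bounded derivatives, set
$$\delta(cu_g)=\sum_{h\in\Gamma}(\partial_hc)\,u_he_Cu_h^*\,u_g .$$
This is the real closable derivation studied in [PS]. Its semigroup is the Ornstein–Uhlenbeck semigroup on $C$, extended by $\phi_t(cu_g)=\phi_t(c)u_g$.

Let $w_g\in\mathcal U(C)$ satisfy $w_{gh}=w_g\alpha_g(w_h)$. Then $u_g\mapsto w_gu_g$ identifies $L\Gamma$ with a subalgebra $N_0\subset M_0$, and $E_C\phi_r(x)=\tau(x)1$ for $x\in N_0$. If $v,v'$ are unitaries normalizing $C$ and $\zeta=ve_Cv'$, then
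$$\langle a\zeta b,\zeta\rangle=\tau\big(v^*E_C(a)v\;v'E_C(b)v'^*\big).$$
This equals $\tau(a)\tau(b)$ when $E_C(a)$ or $E_C(b)$ is scalar. So $N_0$ is transverse.

**1.3. Lemma.** *Let $N_0\subset M_0$ be transverse and $s>0$. There are a right module $\mathcal R_s$ over $L^\infty[0,s]\bar\otimes M_0$ and a right modular isometry*
$$V_s:L^2([0,s];\mathcal K)\to L^2N_0\otimes\mathcal R_s$$
*such that $V_s^*(x\otimes1)V_s=\phi(x)$ for all $x\in N_0$.*

*Proof.* Take the minimal Stinespring dilation of $N_0\ni x\mapsto\phi(x)$, with isometry $V_s$. The right action commutes with the range of this map, so it lifts to the dilation. For a constant function $\zeta\in\mathcal T$ we have
$$\langle x(V_s\zeta)y,V_s\zeta\rangle=\tau(x)\int_0^s\tau(y(r))\,dr .$$
Thus the dilation is spanned by copies of the bimodule $L^2N_0\otimes L^2([0,s];L^2M_0)$. It therefore embeds into a multiple of that bimodule. $\square$

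We use Popa's intertwining criterion [P2]. For subalgebras $Q,P$ of a finite von Neumann algebra, $Q\not\prec P$ means that there are $u_k\in\mathcal U(Q)$ with $\|E_P(xu_ky)\|_2\to0$ for all $x,y$. We call such a sequence *$P$-null*. For $P=\mathbb C$ it exists exactly when $Q$ is diffuse.

Let $e\in P\bar\otimes N_0$ be a projection. A subalgebra $N\subset e(P\bar\otimes N_0)e$ is *strongly nonamenable relative to $P$* if there is no $N$-central state $\Psi$ on $P\bar\otimes\mathbb B(L^2N_0)$ which is normal on $P\bar\otimes N_0$ and has $\Psi(e)=1$; compare [OP1, Section 2]. For $P=\mathbb C$ this says that $N$ has no amenable direct summand [C].

## 2. Two estimates along the semigroup.

The first lemma is a version of the approximate product rule of [Pe], in the vector valued form introduced in [OP2]. Let $P$ be a finite von Neumann algebra and $M=P\bar\otimes M_0$.

**2.1. Lemma.** *Let $\mathcal L$ be a left $P$-module. Suppose that $\xi\in\mathcal L\otimes L^2M_0$ satisfies $\|x\xi\|\le\|x\|_2$ for all $x\in M$. Then for $a\in(M)_1$,*
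$$\|D_s(a\xi)-\phi(a)D_s\xi\|\le3\|D_sa\|^{1/2}.$$
*The corresponding statement holds for right modules.*

*Proof.* Embed $\mathcal L$ into a multiple of $L^2P$. Then $\xi=(x_i)_i$ with $x_i\in M$ and $\sum x_ix_i^*\le1$. We may assume that the family is finite. Write
$$a_r=\phi_r(a),\qquad x_{i,r}=\phi_r(x_i),\qquad f_{i,r}=\phi_r(ax_i)-a_rx_{i,r}.$$
Complete positivity gives $\sum_ix_{i,r}x_{i,r}^*\le1$ and $\sum_if_{i,r}f_{i,r}^*\le4$. For $r>0$,
$$\delta\phi_r(ax_i)-a_r\delta(x_{i,r})=\delta(f_{i,r})+\delta(a_r)x_{i,r}.$$
After summing over $i$ and integrating over $r$, the last term has norm at most $\|D_sa\|$.

To estimate the other term, suppress $i$. The function $r\mapsto f_r$ is continuous in $L^2$, is $C^1$ for $r>0$, and has $f_0=0$. For bounded $y$ in the domain of $\delta$, the product rule gives
$$\begin{aligned}\tau(\dot f_ry)&=-(\delta\phi_r(ax),\delta y)+(\delta a_r,\delta(x_ry))+(\delta x_r,\delta(ya_r))\\&=-(\delta f_r,\delta y)+2(y\,\delta a_r,\delta x_r).\end{aligned}$$
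Take $y=f_r^*$, take real parts, sum over $i$ and integrate. We have $\sum_i\|f_{i,r}^*\delta a_r\|^2\le4\|\delta a_r\|^2$ and $\|D_s\xi\|^2\le1/2$. Hence
$$\sum_i\int_0^s\|\delta f_{i,r}\|^2dr\le4\|D_sa\|\,\|D_s\xi\|\le3\|D_sa\| .$$
Since $\|D_sa\|\le1$ and $1+\sqrt3<3$, the estimate follows. The statement for right modules follows by taking adjoints. $\square$

The function $F$ in the next lemma is the fidelity of $\rho_s$ and $\sigma$. Part (ii) is an instance of Alberti's variational formula [Al]. Part (iii) is analogous to the classical identity between entropy production and Fisher information.

**2.2. Lemma.** *Let $\mathcal C$ be a von Neumann algebra with a normal faithful finite trace. Let $\sigma\in\mathcal C$ be positive and invertible, and let $S\in\mathcal C\bar\otimes M_0$ be positive. Put*
$$\rho_s=\phi_s(S)+\sigma,\qquad X_s=(\sigma^{1/2}\rho_s\sigma^{1/2})^{1/2},\qquad F(s)=\tau(X_s),\qquad Y_s=\sigma^{-1/2}X_s\sigma^{-1/2}.$$

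*(i) $Y_s\ge1$ and $\tau((Y_s-1)\sigma)=F(s)-\tau(\sigma)$.*

*(ii) If $w\in\mathcal C\bar\otimes M_0$, $0\le w\le1$ and $0<\gamma<1$, then*
$$2\big(F(s)-\tau(\sigma)\big)\le\tau\big(\phi_s(S)(1-w)\big)+\gamma\,\tau(S)+\gamma^{-1}\tau(\sigma w).$$

*(iii) $F$ is continuous and nondecreasing, and it is $C^1$ on $(0,\infty)$. For $s>0$ and $\xi\in L^2\mathcal C\otimes\mathcal K$,*
$$|\langle\delta\phi_s(S),\xi\rangle|^2\le2F'(s)\,\big(\langle Y_s\xi\rho_s,\xi\rangle+\langle\rho_s\xi Y_s,\xi\rangle\big).$$

*Proof.* (i). Since $\rho_s\ge\sigma$, we have $X_s^2\ge\sigma^2$ and hence $X_s\ge\sigma$. The trace identity is immediate.

(ii). Let $W=1-w+\gamma w$. Then $W\le1$ and $W^{-1}\le1+\gamma^{-1}w$. The claim follows from
$$F(s)=\|\rho_s^{1/2}\sigma^{1/2}\|_1\le\|\rho_s^{1/2}W^{1/2}\|_2\|W^{-1/2}\sigma^{1/2}\|_2\le\tfrac12\big(\tau(\rho_sW)+\tau(\sigma W^{-1})\big).$$

(iii). The $\rho_s$ are uniformly bounded and bounded below. They depend continuously on $s$ in $L^2$, and are $C^1$ for $s>0$. This gives the regularity of $F$, with $F'(s)=\frac12\tau(Z_s\dot\rho_s)$, where $Z_s=Y_s^{-1}$.

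Fix $s>0$ and drop it from the notation. Both $Y$ and $Z$ lie in the domain of $\delta$. From $\rho=Y\sigma Y$, $\delta\sigma=0$ and $\delta Y=-Y\delta(Z)Y$ we obtain
$$\delta\phi_s(S)=\delta\rho=-Y\delta(Z)\rho-\rho\,\delta(Z)Y .$$
Therefore
$$2F'(s)=-\langle\delta\rho,\delta Z\rangle=\|Y^{1/2}\delta(Z)\rho^{1/2}\|^2+\|\rho^{1/2}\delta(Z)Y^{1/2}\|^2 .$$
Now pair the formula for $\delta\rho$ with $\xi$ and apply the Cauchy–Schwarz inequality. $\square$

## 3. Deformations of amenable subalgebras.

In this section and the next, $N_0\subset M_0$ is transverse, $P$ is a finite von Neumann algebra, and $M=P\bar\otimes M_0$. We fix a nonzero projection $e\in P\bar\otimes N_0$ and an amenable von Neumann subalgebra $Q\subset e(P\bar\otimes N_0)e$ with unit $e$.

By Connes' theorem [C], $Q$ is generated by an increasing sequence of finite dimensional subalgebras $Q_n\ni e$. Moreover, every $M$-$Q$ bimodule defines a representation of
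$$\mathcal B=Q^{\rm op}\otimes_{\min}M .$$
The vector $\Omega_te\in\mathcal H_te$ gives a positive functional $\omega_t$ on $\mathcal B$, of norm $\tau(e)$:
$$\omega_t(q^{\rm op}\otimes x)=\tau(q\,\phi_t(x)),\qquad\omega_{t+s}=\omega_t\circ\phi_s .$$

Let $\mathcal D$ be the von Neumann algebra on $L^2(M)e$ generated by the left action of $P$ and the right action of $Q$. Put $\mathcal N=\mathcal D\bar\otimes M_0$. There is a natural homomorphism $\pi:\mathcal B\to\mathcal N$ with weakly dense range. The vector $e\otimes1\in L^2(M)e\otimes L^2M_0$ gives the functional
$$\sigma(q^{\rm op}\otimes x)=\tau(qE_P(x)).$$
When $P=\mathbb C$, we simply have $\mathcal N=Q^{\rm op}\bar\otimes M_0$ and $\sigma=\tau\otimes\tau$.

**3.1. Definition.** A functional on $\mathcal B$ is *normal* if it is the composition of $\pi$ with a normal functional on $\mathcal N$. Let $z\in\mathcal B^{**}$ be the central support of $\pi$. We put
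$$\omega_t^a=\omega_t(z\,\cdot),\qquad\omega_t^\perp=\omega_t-\omega_t^a,\qquad m(t)=\|\omega_t^a\| .$$
Thus $\omega_t^a$ is the largest normal positive functional dominated by $\omega_t$.

**3.2. Lemma.** *(i) $\omega_t^a\circ\phi_s\le\omega^a_{t+s}$. In particular $m$ is nondecreasing.*

*(ii) If $u_k\in\mathcal U(Q)$ is $P$-null, then $m(t)\le\liminf_k\big(\tau(e)-\tau(u_k^*\phi_t(u_k))\big)$. In particular $m(0)=0$.*

*Proof.* (i). The map $\phi_s$ is normal on $\mathcal N$. So $\omega_t^a\circ\phi_s$ is normal, and it is dominated by $\omega_{t+s}$.

(ii). Let $x_k=\bar u_k\otimes u_k$. For $\xi,\xi'\in L^2(M)e$ and $y,y'\in M_0$,
$$|\langle\pi(x_k)(\xi\otimes y),\xi'\otimes y'\rangle|\le\|E_P(y'^*u_ky)\xi\|\,\|\xi'\|\to0 .$$
Hence $\omega_t^a(x_k)\to0$. On the other hand, $\tau(u_k^*\phi_t(u_k))=\omega_t(x_k)\le|\omega^a_t(x_k)|+\tau(e)-m(t)$. $\square$

The main estimate is a converse to (ii).

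**3.3. Theorem.** *For all $b\in(Q)_1$ and $t>0$ we have $\|D_tb\|\le(1+\sqrt2)\,m(t)^{1/2}$.*

*Proof.* The map $b\mapsto\|D_tb\|$ is a $\|\cdot\|_2$-continuous seminorm. So we may assume that $b$ is a unitary in some $Q_n$, and after renumbering that $b\in\mathcal U(Q_1)$.

Fix a step function $\zeta:[0,t]\to L^2P\otimes\mathcal K$ whose values are linear combinations of vectors $p_i\otimes\zeta_i$, $1\le i\le l$, with $p_i\in\mathcal U(P)$ and $\zeta_i\in\mathcal T$. Such functions are dense, so it suffices to prove
$$|\langle D_tb,\zeta\rangle|\le(1+\sqrt2)\,m(t)^{1/2}\|\zeta\| . \tag{3.1}$$
Below, $C$ denotes constants which depend only on $\zeta$.

*Step 1: splitting the evolution.* Let $k\ge1$, $h=t/k$, $t_j=jh$ and $\varepsilon_j=m(t_{j+1})-m(t_j)$. For $s\in[t_j,t_{j+1})$ put
$$R_s=\omega^a_{t_j}\circ\phi_{s-t_j},\qquad S_s=\omega^\perp_{t_j}\circ\phi_{s-t_j}.$$
Then $\omega_s=R_s+S_s$. By Lemma 3.2(i), the functional $\Lambda_j=\omega^a_{t_{j+1}}-\omega^a_{t_j}\circ\phi_h$ is positive of norm $\varepsilon_j$, and
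$$\omega^\perp_{t_j}\circ\phi_h=\omega^\perp_{t_{j+1}}+\Lambda_j . \tag{3.2}$$

For $0\le\psi\le\omega_s$ and $q\in Q$, define $q_\psi$ by $\tau(q_\psi x)=\psi(q^{\rm op}\otimes x)$ for $x\in M$. If $q\ge0$, then $0\le q_\psi\le\phi_s(q)$. So $q\mapsto q_\psi$ is a positive contraction from $Q$ to $M$. In particular $\|b_\psi\|\le1$, and clearly $\|b_\psi\|_1\le\|\psi\|$. Write
$$\phi_s(b)=r_s+y_s,\qquad r_s=b_{R_s},\qquad y_s=b_{S_s}.$$

*Step 2: the normal part.* On each interval, $r_s$ evolves by the semigroup. At $t_{j+1}$ it jumps by $b_{\Lambda_j}$. For contractions we have $\|x\|_2^2-\|y\|_2^2\le2\|x-y\|_1$. Hence (1.1) gives
$$2\int_0^t\|\delta r_s\|^2ds\le\|r_0\|_2^2+\sum_{j=0}^{k-2}\big(\|r_{t_{j+1}}\|_2^2-\|\phi_hr_{t_j}\|_2^2\big)\le m(0)+2\sum_j\varepsilon_j\le2m(t). \tag{3.3}$$

*Step 3: densities and a reference functional.* Put $\mathcal C_n=Q_n^{\rm op}\otimes P$, so that $\mathcal C_n\bar\otimes M_0=Q_n^{\rm op}\otimes M\subset\mathcal B$. Write $\psi^{(n)}$ for the density of the restriction of a functional $\psi$ to this algebra. If $(q_i)$ is an orthonormal basis of $Q_n$ and $0\le\psi\le\omega_s$, then $\psi^{(n)}=\sum_i\bar q_i\otimes(q_i)_\psi$. In particular
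$$\omega_0^{(n)}\in\mathcal C_n\bar\otimes N_0,\qquad\omega_s^{(n)}=\phi_s(\omega_0^{(n)}),\qquad({\rm id}\otimes\tau)(\omega_s^{(n)})=\sigma^{(n)}\in\mathcal C_n .$$

Let $\hat\zeta_s=\bar b\otimes\zeta(s)\in L^2\mathcal C_n\otimes\mathcal K$. The formula for the densities gives
$$\langle\delta y_s,\zeta(s)\rangle=\langle\delta S_s^{(n)},\hat\zeta_s\rangle . \tag{3.4}$$
The partial trace of $\omega_s^{(n)}$ over $Q_n^{\rm op}$ is $\phi_s(e)\le1$. Since $b$ is unitary,
$$\langle\hat\zeta_s\omega_s^{(n)},\hat\zeta_s\rangle+\langle\omega_s^{(n)}\hat\zeta_s,\hat\zeta_s\rangle\le2\|\zeta(s)\|^2 . \tag{3.5}$$

Put $c_i=\bar b\otimes p_i\in\mathcal U(\mathcal C_1)$. Let $\chi$ be either $\omega_s^{(n)}$ or a positive element of $\mathcal C_n$, and let $\chi'=({\rm id}\otimes\tau)(\chi)\in\mathcal C_n$. For positive $y\in\mathcal C_n\bar\otimes M_0$, transversality gives
$$\langle y(c_i\otimes\zeta_i)\chi,c_i\otimes\zeta_i\rangle=\tau(y\,c_i\chi'c_i^*),\qquad\langle\chi(c_i\otimes\zeta_i)y,c_i\otimes\zeta_i\rangle=\tau(y\,c_i^*\chi'c_i).$$
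The left sides are values of positive quadratic forms, and $\hat\zeta_s$ is a linear combination of the vectors $c_i\otimes\zeta_i$. Therefore
$$\langle y\hat\zeta_s\chi,\hat\zeta_s\rangle+\langle\chi\hat\zeta_sy,\hat\zeta_s\rangle\le C\sum_i\tau\big(y(c_i\chi'c_i^*+c_i^*\chi'c_i)\big). \tag{3.6}$$

Fix $0<\eta<1$. Give the elements $g$ of the group generated by $c_1,\dots,c_l$ weights $\lambda_g$ proportional to $(4l)^{-|g|}$ with $\sum\lambda_g=\eta$, where $|g|$ is word length. The functional $\nu=\sum_g\lambda_g\,\sigma(g^*\cdot g)$ is normal. Put $\nu_n=\nu^{(n)}+1/n$. This is a positive invertible element of $\mathcal C_n$, and
$$\tau(\nu_n)\le\eta+1/n,\qquad c_i^{\pm1}(\sigma^{(n)}+\nu_n)c_i^{\mp1}\le C\eta^{-1}\nu_n . \tag{3.7}$$

*Step 4: the singular part.* On the $j$-th interval, apply Lemma 2.2 with $\mathcal C=\mathcal C_n$, reference element $\nu_n$, and $S=(\omega^\perp_{t_j})^{(n)}$. Call the resulting function $F_{j,n}$, defined on $[0,h]$. We claim that
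$$\limsup_n\,2\big(F_{j,n}(h)-\tau(\nu_n)\big)\le\varepsilon_j . \tag{3.8}$$

Let $0<\gamma<1$. Applying Kaplansky's theorem to $1-z$, we find $w\in\mathcal B$ with $0\le w\le1$ and
$$\omega^\perp_{t_{j+1}}(1-w)<\gamma,\qquad\nu(w)<\gamma^2 .$$
Both functionals have normal restrictions to $Q^{\rm op}$. So these inequalities persist when $w$ is replaced by $(E_{Q_n^{\rm op}}\otimes{\rm id})(w)$ for large $n$. By (3.2) and Lemma 2.2(ii), the left side of (3.8) is at most $\varepsilon_j+3\gamma$. This proves the claim.

Let $Y_s$ be the element given by Lemma 2.2 at time $s-t_j$, and let $\rho_s=S_s^{(n)}+\nu_n$. Each $F_{j,n}$ is nondecreasing and at least $\tau(\nu_n)$. So (3.8) and Lemma 2.2(i) give, as $n\to\infty$,
$$\sum_j\int_0^h2F_{j,n}'\le m(t)+o(1),\qquad\int_0^t\tau\big((Y_s-1)\nu_n\big)ds\le h+o(1). \tag{3.9}$$
We have $\rho_s\le\omega_s^{(n)}+\nu_n$. Write $Y_s=1+(Y_s-1)$, and use (3.5), (3.6) and (3.7). This gives
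$$\langle Y_s\hat\zeta_s\rho_s,\hat\zeta_s\rangle+\langle\rho_s\hat\zeta_sY_s,\hat\zeta_s\rangle\le2\|\zeta(s)\|^2+C(\eta+1/n)+C\eta^{-1}\tau\big((Y_s-1)\nu_n\big).$$
Combine this with (3.4), Lemma 2.2(iii), (3.9) and the Cauchy–Schwarz inequality in $s$. Letting $n\to\infty$, we obtain
$$\Big|\int_0^t\langle\delta y_s,\zeta(s)\rangle\,ds\Big|^2\le m(t)\big(2\|\zeta\|^2+C\eta+C\eta^{-1}h\big).$$
Together with (3.3), this yields
$$|\langle D_tb,\zeta\rangle|\le m(t)^{1/2}\Big(\|\zeta\|+\big(2\|\zeta\|^2+C\eta+C\eta^{-1}h\big)^{1/2}\Big).$$
Let $k\to\infty$ and then $\eta\to0$. This proves (3.1). $\square$

**3.4. Corollary.** *If $u_k\in\mathcal U(Q)$ is $P$-null, then for all $t>0$,*
$$\sup_{b\in(Q)_1}\|b-\phi_t(b)\|_2^2\le12\liminf_k\|u_k-\phi_t(u_k)\|_2 .$$

*Proof.* Combine (1.1), Theorem 3.3 and Lemma 3.2(ii), and note that $2(1+\sqrt2)^2<12$. $\square$

With $P=\mathbb C$ and Example 1, this is Theorem 0.4. It shows in particular that an amenable subalgebra which has diffuse intersection with the kernel of $\delta$ is contained in that kernel.

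## 4. Normalizers.

**4.1. Theorem.** *Let $Q\subset N\subset e(P\bar\otimes N_0)e$, where $Q$ is amenable and regular in $N$. Suppose that $Q\not\prec P$ and that $N$ is strongly nonamenable relative to $P$. Then $\phi_t\to{\rm id}$ uniformly on $(N)_1$.*

*Proof.* Let $\mathcal V$ be the normalizer of $Q$ in $N$. For $v\in\mathcal V$ put $\tilde v=v+1-e$. We use the standard form
$$L^2\mathcal N=L^2\mathcal D\otimes L^2M_0,$$
which is an $M$-$M$ bimodule. Let $\xi_t$ be the vector in the positive cone which represents $\omega_t^a$. Then $\|\xi_t\|^2=m(t)$, and for $a\in M$,
$$\|\xi_ta^*\|^2=\|a\xi_t\|^2\le\tau(e\phi_t(a^*a))\le\|a\|_2^2 . \tag{4.1}$$

*Step 1: the vectors $\xi_t$ are almost invariant.* For $v\in\mathcal V$, define an automorphism of $\mathcal B$ by
$$\gamma_v(q^{\rm op}\otimes x)=(vqv^*)^{\rm op}\otimes\tilde vx\tilde v^* .$$
The functional $\omega_t\circ\gamma_v$ is given by the vector $\tilde v^*\Omega_t\tilde ve$. Hence $\|\omega_t\circ\gamma_v-\omega_t\|\to0$ as $t\to0$.

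Right multiplication by $v^*$ on $L^2(M)e$ implements an automorphism $\beta_v$ of $\mathcal D$ which fixes $P$ pointwise. So $\gamma_v$ induces the automorphism ${\rm Ad}(\tilde v)\circ(\beta_v\otimes{\rm id})$ of $\mathcal N$. Consequently $\gamma_v$ fixes $z$, and $\|\omega_t^a\circ\gamma_v-\omega_t^a\|\to0$.

Let $U_v$ be the canonical implementation of $\beta_v$ on $L^2\mathcal D$. It commutes with both actions of $P$. The Powers–Størmer inequality gives
$$\lim_{t\to0}\|\tilde v(U_v\xi_t)\tilde v^*-\xi_t\|=0 . \tag{4.2}$$

*Step 2: we have $\lim_{s\to0}\limsup_{t\to0}\|D_s\xi_t\|=0$.* Otherwise there are $c>0$ and $s_j,t_j\to0$ such that $\eta_j=D_{s_j}\xi_{t_j}$ has norm at least $c$. By (4.1), (4.2) and two applications of Lemma 2.1,
$$\|\phi(\tilde v)(U_v\eta_j)\phi(\tilde v^*)-\eta_j\|\to0\qquad(v\in\mathcal V). \tag{4.3}$$

Using Lemma 1.3, put $\theta_j=(1\otimes V_{s_j})\eta_j\in L^2\mathcal D\otimes L^2N_0\otimes\mathcal R_{s_j}$. Taking a limit along a free ultrafilter, define a state on $P\bar\otimes\mathbb B(L^2N_0)$ by
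$$\Psi(T)=\lim_j\|\theta_j\|^{-2}\langle T\theta_j,\theta_j\rangle .$$

Fix $v\in\mathcal V$, and let $K_j$ be the composition of $U_v$ with right multiplication by $\phi(\tilde v^*)$. This is a contraction which commutes with $P\bar\otimes\mathbb B(L^2N_0)$. By (4.3), $\langle\tilde vK_j\theta_j,\theta_j\rangle-\|\theta_j\|^2\to0$. Since $\tilde vK_j$ is a contraction, it follows that
$$\|\tilde vK_j\theta_j-\theta_j\|\to0,\qquad\|K_j^*K_j\theta_j-\theta_j\|\to0 .$$
Hence $\Psi(\tilde v^*T\tilde v)=\Psi(T)$ for all $T$.

For $a\in(P\bar\otimes N_0)_1$, Lemma 2.1 and (4.1) give
$$|\Psi(a)|\le c^{-1}\limsup_j\|\phi(a)\eta_j\|\le c^{-1}\limsup_j\|a\xi_{t_j}\|\le c^{-1}\|ae\|_2 .$$
So $\Psi$ is normal on $P\bar\otimes N_0$, and $\Psi(e)=1$. By the Cauchy–Schwarz inequality and Kaplansky's theorem, centrality passes from $\mathcal V$ to $N$. This contradicts the hypothesis on $N$.

*Step 3: we have $m(t)\to0$ as $t\to0$.* Suppose that $m_0=\lim_{t\downarrow0}m(t)>0$. The function $m$ is monotone, so its points of continuity are dense. By Step 2 and (1.1), we can choose such a point $s>0$ with
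$$\liminf_{t\to0}\langle\phi_s\xi_t,\xi_t\rangle\ge\liminf_{t\to0}\|\phi_s\xi_t\|^2\ge m_0/2 . \tag{4.4}$$

For $w\in\mathcal N$ and $\xi\in L^2\mathcal N$ we have
$$\|w\,\phi_s\xi\|^2\le\langle\phi_s(w^*w)\xi,\xi\rangle .$$
Indeed, consider the isometries $W_1x=\Omega_sx$ and $W_2x=x\Omega_s$ on $L^2M_0$, tensored with the identity of $L^2\mathcal D$. Then $W_2^*W_1=\phi_s$, the map $W_2$ is left modular, and $W_1^*w^*wW_1=\phi_s(w^*w)$.

Let $w\in\mathcal B$ with $0\le w\le1$. Using Lemma 3.2(i), we get
$$\langle\phi_s\xi_t,\xi_t\rangle\le\|w\,\phi_s\xi_t\|+\|(1-w)\xi_t\|\le\omega^a_{t+s}(w)^{1/2}+\omega_t(1-w)^{1/2}.$$
The functional $\omega^a_{t+s}-\omega_s^a\circ\phi_t$ is positive, of norm $m(t+s)-m(s)$, and this tends to $0$ with $t$. So (4.4) implies
$$m_0/2\le\omega_s^a(w)^{1/2}+\omega_0(1-w)^{1/2}.$$
By Lemma 3.2(ii), $\omega_0(z)=0$. Letting $w$ approximate $1-z$ makes the right side arbitrarily small, which is a contradiction.

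Theorem 3.3 now shows that $\epsilon(s):=\sup_{b\in(Q)_1}\|D_sb\|$ tends to $0$ as $s\to0$.

*Step 4: passing to the normalizer.* Let $u_k\in\mathcal U(Q)$ be $P$-null, let $v\in\mathcal V$, and put $u_k'=v^*u_k^*v\in Q$. Since $v=u_kvu_k'$, Lemma 2.1 gives
$$\|D_sv-\phi(u_k)(D_sv)\phi(u_k')\|\le6\,\epsilon(s)^{1/2}. \tag{4.5}$$
Put $\theta=(1\otimes V_s)D_sv$. Then
$$\langle\phi(u_k)(D_sv)\phi(u_k'),D_sv\rangle=\langle u_k\theta\,\phi(u_k'),\theta\rangle .$$
This tends to $0$ as $k\to\infty$. Indeed, for $x,x'\in N_0$ and $\vartheta,\vartheta'\in L^2P\otimes\mathcal R_s$, the corresponding coefficient between $x\otimes\vartheta$ and $x'\otimes\vartheta'$ is bounded by $\|E_P(x'^*u_kx)\vartheta\|\,\|\vartheta'\|$, and such vectors are total.

Pairing (4.5) with $D_sv$ gives $\|D_sv\|\le6\epsilon(s)^{1/2}$ for all $v\in\mathcal V$. Lemma 1.1, applied to the group $\{\tilde v:v\in\mathcal V\}$, finishes the proof. $\square$

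*Proof of Theorem 0.1.* Apply Theorem 4.1 to Example 1, with $P=\mathbb C$, $N_0=N$ and $e=1$. $\square$

**4.2. Corollary.** *Let $\{\phi_t\}$ be the semigroup of a real closable derivation from $M$ into $(L^2M\otimes L^2M)^{\oplus\infty}$. Let $Q\subset M$ be diffuse and amenable, and put $N=\mathcal N_M(Q)''$. Let $e$ be the largest central projection of $N$ such that $Ne$ has no amenable direct summand. Then $\phi_t\to{\rm id}$ uniformly on $(Ne)_1$.*

*In particular, if each $\phi_t$, $t>0$, is compact on $L^2M$, then $N$ is amenable for every such $Q$; that is, $M$ is strongly solid.*

*Proof.* If $e\ne0$, apply Theorem 4.1 to $Qe\subset Ne$. If the $\phi_t$ are compact, uniform convergence makes $(Ne)_1$ totally bounded in $\|\cdot\|_2$. This is impossible because $Ne$ is diffuse. $\square$

The last statement applies to $L\Gamma$ whenever $\Gamma$ has a proper cocycle into $(\ell^2\Gamma)^{\oplus\infty}$. These are the groups for which [Pe] proves primeness of all nonamenable subfactors.

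**4.3. Corollary.** *Let $N$ be a nonamenable II$_1$ factor which is not $L^2$-rigid, and let $P$ be a finite factor. Then every amenable regular subalgebra $Q\subset P\bar\otimes N$ satisfies $Q\prec P$. In particular $P\bar\otimes N$ has no Cartan subalgebra.*

*Proof.* Since $N$ is a nonamenable factor, $P\bar\otimes N$ is strongly nonamenable relative to $P$. If $Q\not\prec P$, then Theorem 4.1 shows that every deformation as in Example 1 converges uniformly on $1\otimes(N)_1$, contrary to the hypothesis. If $Q$ were a Cartan subalgebra, then taking relative commutants in $Q\prec P$ would give $N\prec Q$ [Va, Lemma 3.5]. This is impossible, as $Q$ is abelian. $\square$

## 5. Cartan subalgebras and cocycle superrigidity.

**5.1. Theorem.** *Let $\Gamma$ be a countable nonamenable group. Suppose that there are a trace preserving action $\Gamma\curvearrowright A$ and an amenable regular subalgebra $Q\subset A\rtimes\Gamma$ with $Q\not\prec A$. Then, whenever $L\Gamma$ is embedded as a transverse subalgebra $N_0\subset M_0$, the deformation converges uniformly on $(N_0)_1$.*

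*Proof.* Put $P=A\rtimes\Gamma$, and let $\Theta:P\to P\bar\otimes L\Gamma$ be the trace preserving embedding given by $\Theta(au_g)=au_g\otimes u_g$. Choose an $A$-null sequence $v_k\in\mathcal U(Q)$. Since
$$E_{P\otimes1}\big(\Theta(v_k)(1\otimes u_g^*)\big)=E_A(v_ku_g^*)u_g\otimes1,$$
the sequence $\Theta(v_k)$ is $(P\otimes1)$-null.

A $\Theta(P)$-central state on $P\bar\otimes\mathbb B(\ell^2\Gamma)$ would restrict to an invariant mean on $1\otimes\ell^\infty\Gamma$. So $\Theta(P)$ is strongly nonamenable relative to $P\otimes1$.

By Theorem 4.1, the deformation converges uniformly on the unit ball of $\Theta(P)$, and in particular on the unitaries $u_g\otimes u_g$. Hence it converges uniformly on $\{u_g\}\subset N_0$. Now apply Lemma 1.1. $\square$

To untwist cocycles we use the part of Popa's cocycle superrigidity theorem which depends only on malleability and weak mixing. It is proved in [P3]; see [PS] for the Gaussian form used here.

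**5.2. Lemma** (Popa). *In Example 2, let $(w_g)$ be a cocycle with values in a closed subgroup $\mathcal G\subset\mathcal U(P_0)$, where $\Gamma$ is infinite. If $\sup_g\|\phi_t(w_g)-w_g\|_2\to0$ as $t\to0$, then $(w_g)$ is cohomologous, as a $\mathcal G$-valued cocycle, to a homomorphism.*

The hypothesis is uniform convergence on $\{w_g\}$ of the s-malleable deformation of the Gaussian action. Indeed, if $\beta_r$ is the rotation by the angle $r$ on $\mathbb R^\Gamma\times\mathbb R^\Gamma$ and $\cos r=e^{-t}$, then $\|\beta_r(w_g)-w_g\|_2^2=2-2\tau(w_g^*\phi_t(w_g))$.

*Proof of Theorem 0.2.* The second assertion in (1) follows from the first, because two Cartan subalgebras of a II$_1$ factor are unitarily conjugate as soon as one intertwines into the other [P1, Theorem A.1].

Suppose that (1) fails, so that Theorem 5.1 applies. By Example 1, $L\Gamma$ is $L^2$-rigid. Let $(w_g)$ be a cocycle for the Bernoulli shift with values in a closed subgroup of $\mathcal U(P_0)$. By Example 2, $\phi_t$ converges uniformly on $\{w_gu_g\}$, and hence on $\{w_g\}$. By Lemma 5.2 the cocycle untwists. So (2) holds. $\square$

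*Proof of Corollary 0.3.* In each case (1) fails. In the first two cases take $A=\mathbb C$, and let $Q$ be the von Neumann algebra of the normal subgroup or the Cartan subalgebra. In the third case, at least one of the two Cartan subalgebras is not conjugate to $L^\infty(X)$. $\square$

**5.3. Remarks.** 1. We have not proved that the crossed product of every nonamenable Bernoulli shift has a unique Cartan subalgebra. Theorem 0.2 shows only that a counterexample with diffuse base would be $\mathcal U_{\rm fin}$-cocycle superrigid.

2. We use $L^2$-rigidity in the original sense of [Pe]. The formally stronger notion in [PS] allows bimodules which are coarse only over the subalgebra. Our argument covers such a bimodule when the subalgebra is transverse, as in Example 2, and we make no claim otherwise.
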